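\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\prH}{\operatorname{pr}_{\mathcal{H}}}
\newcommand{\prZ}{\operatorname{pr}_{Z}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

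\title{Deformations and stability of generalized K\"ahler structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finite-dimensional locally complete family of deformations for every generalized K\"ahler structure on a compact manifold. Small deformations of its two generalized complex structures can be prescribed independently, up to an obstruction in the groups $H^{0,2}$ of the two underlying complex manifolds. This gives a stability theorem of Kodaira--Spencer type which, unlike Goto's, needs no closed pure spinor. It applies to compact Lie groups and to all generalized K\"ahler four-manifolds with odd first Betti number. We also show that stability fails in general. The proof uses the Nash--Moser theorem to move one structure by an exact autoequivalence until it commutes with the other.
\end{abstract}

\tableofcontents

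\section{Introduction}

\emph{Generalized K\"ahler structures} were defined by Gualtieri~\cite{GuK} as commuting pairs $(\J_1,\J_2)$ of generalized complex structures whose product is definite. They are equivalent to the bi-Hermitian structures which Gates, Hull and Ro\v{c}ek~\cite{GHR} found on the targets of $N=(2,2)$ supersymmetric $\sigma$-models. In particular, a generalized K\"ahler manifold $M$ carries two ordinary complex structures. We denote the resulting complex manifolds by $X_+$ and $X_-$.

Kodaira and Spencer~\cite{KS} proved that small deformations of a compact K\"ahler manifold are K\"ahler. The corresponding \emph{stability problem} asks whether every small deformation of $\J_1$ can be matched by a deformation of $\J_2$ so that the pair remains generalized K\"ahler. Goto~\cite{Go1} proved this for analytic one-parameter deformations, assuming that $\J_2$ is defined by a closed pure spinor. Cavalcanti~\cite{Cav} gave a shorter proof under the same assumption. The spinor is essential to both arguments, since it lets them solve the deformation equations by Hodge theory on differential forms.

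This assumption excludes the basic examples with torsion. A closed pure spinor pairs nontrivially with its conjugate and so has a nonzero class in twisted de Rham cohomology. That cohomology vanishes on the standard Hopf surface and on every non-abelian compact Lie group with its Cartan three-form. Particular deformations, among them the analogue of a change of K\"ahler potential, were constructed in~\cite{Hi2,GuH,GS,AGJ}. To our knowledge, however, there has been no stability theorem without a closed spinor, and no analogue for the pair $(\J_1,\J_2)$ of the locally complete families of Kuranishi~\cite{Kur} and Gualtieri~\cite{GuC}.

We supply both. Let $L_i$ be the Lie algebroid of $\J_i$, and let $\mathcal K_i\subset H^2(M,L_i)$ be the base of its Kuranishi family $\J_{i,t}$. Put
\[
\HH^k:=H^{0,k}(X_+)\oplus H^{0,k}(X_-).
\]
There are natural real linear restriction maps $\rho_i\colon H^2(M,L_i)\to\HH^2$.

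\begin{theorem*}[cf.\ Theorem~\ref{thm:def}]
Let $(\J_1,\J_2)$ be a generalized K\"ahler structure on an exact Courant algebroid over a compact manifold. On a neighborhood of $0$ in $H^2(M,L_1)\oplus H^2(M,L_2)\oplus\HH^1$ there are a smooth family of exact autoequivalences $F_\tau$, $\tau=(t_1,t_2,h)$, and a smooth map $\phi$ to $\HH^2$ with $D\phi(0)\tau=\rho_1t_1-\rho_2t_2$, such that
\[
(\J_{1,t_1},F_\tau^*\J_{2,t_2})\text{ is generalized K\"ahler}\iff t_1\in\mathcal K_1,\ t_2\in\mathcal K_2,\ \phi(\tau)=0.
\]
Up to exact autoequivalences and changes of potential, every nearby generalized K\"ahler structure is one of these.
\end{theorem*}

The stability problem is thereby reduced to a finite-dimensional equation. Call a family of deformations of $\J_i$ \emph{transversal} if $\rho_i$ maps its Kodaira--Spencer classes onto $\HH^2$.

\begin{theorem*}[cf.\ Section~\ref{sec:stab}]
If $\J_2$ has a transversal family, then every small deformation of $\J_1$ has a generalized K\"ahler partner, which depends smoothly on it. The converse holds if $\J_1$ has a transversal family. Both structures have such a family in the following cases:
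\begin{enumerate}
\item $H^{0,2}(X_+)=H^{0,2}(X_-)=0$, which includes all four-manifolds with odd first Betti number;
\item the standard structures on compact Lie groups of even dimension.
\end{enumerate}
On the other hand, the K\"ahler form of a quintic surface has arbitrarily small symplectic deformations with no generalized K\"ahler partner at all.
\end{theorem*}

A structure with a closed pure spinor has a transversal family. So we also obtain Goto's existence statement, for all small deformations and for smooth families.

The method is borrowed from Cort\'es and Pilatus~\cite{CP1,CP}. To prove local completeness for a single generalized complex structure, they restrict to \emph{exact} autoequivalences, which act infinitesimally by the Dorfman bracket. The linearized action is then the differential of an elliptic complex, and the Nash--Moser theorem produces an autoequivalence that imposes a gauge condition. We let the exact autoequivalences act on only one member of a pair, and use them to impose commutativity. Three further points are needed.

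First, the failure of two structures to commute is measured by a pair $\kappa$ of $(0,2)$-forms, one on $X_+$ and one on $X_-$. The linearized action on $\kappa$ turns out to be the sum of the two Dolbeault operators. Second, gauge fixing only yields $\dbar^*\kappa=0$. We prove a nonlinear Bianchi identity, which shows that $\kappa$ is then controlled by its harmonic part. Third, the solutions still depend on four real functions. Only three of them come from symmetries, while the fourth changes the potential. We remove all four by an ordinary differential equation in $\HH^1$. The overall picture resembles the deformation theory of generalized complex branes~\cite{KM,Col}, where the relevant cohomology is also that of a Lie subalgebroid.

\textbf{Outline of the paper.} Section~\ref{sec:pre} fixes the setting and the notion of equivalence. In Section~\ref{sec:act} we parametrize exact autoequivalences and study their effect on $\kappa$. The deformation theorem is proved in Section~\ref{sec:def}. Section~\ref{sec:stab} contains the stability theorem and the examples. One computation and the required Nash--Moser theory are deferred to the appendices.

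\section{Generalized K\"ahler structures on exact Courant algebroids}\label{sec:pre}

We recall generalized complex structures and their Kuranishi families, and then attach an elliptic complex to a generalized K\"ahler structure. Throughout, $M$ is compact and connected of dimension $2n$. Spaces of sections carry the $C^\infty$-topology, and ``small'' refers to it. We write $\|\cdot\|_k$ for the $W^{k,2}$-norm.

For an elliptic complex $(\A^\bullet,\dd)$ of first-order operators, with a choice of metrics, let $\mathcal H^k$ be the harmonic space and $\prH$ the projection to it. Let $Q$ be the composition of $\dd^*$ with the Green's operator. Then
\[
\id=\prH+\dd Q+Q\dd,
\]
the map $\prZ:=\id-Q\dd$ projects onto the closed elements, and $Qu=0$ if and only if $\dd^*u=0$.

\subsection{Courant algebroids and autoequivalences}

Fix a closed three-form $H$. Let $E=TM\oplus T^*M$, with anchor $\pi\colon E\to TM$ and
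\begin{align*}
\langle X+\alpha,Y+\beta\rangle&=\tfrac12(\alpha(Y)+\beta(X)),\\
[X+\alpha,Y+\beta]&=[X,Y]+\mathcal L_X\beta-\iota_Y\dd\alpha+\iota_Y\iota_XH.
\end{align*}
Every exact Courant algebroid is of this form. We have $\pi[u,v]=[\pi u,\pi v]$ and
\begin{equation}\label{eq:ax}
\pi(u)\langle v,w\rangle=\langle[u,v],w\rangle+\langle v,[u,w]\rangle,\qquad
\pi(w)\langle u,v\rangle=\langle[u,v]+[v,u],w\rangle.
\end{equation}
It follows that all sections $y,u,v$ satisfy
\begin{equation}\label{eq:d}
-\langle[y,u],v\rangle=\pi(u)\langle y,v\rangle-\pi(v)\langle y,u\rangle-\langle y,[u,v]\rangle.
\end{equation}

An \emph{autoequivalence} $F$ consists of a diffeomorphism $f$ and a two-form $B$ with $f^*H=H+\dd B$. It acts on sections by $F^*=e^Bf^*$, where $e^B(X+\alpha)=X+\alpha+\iota_XB$, and on endomorphisms by conjugation. It is \emph{exact} if it is the endpoint of a smooth path $F_t$ from the identity with $\frac{\dd}{\dd t}F_t^*=\ad_{y_t}F_t^*$ for a smooth path $y_t\in\Gamma(E)$. Here $\ad_y=[y,\cdot]$. Since $M$ is compact, every time-dependent section has a flow by exact autoequivalences. See~\cite{GuC,RT,CP} for these groups.

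\subsection{Generalized complex structures}

A \emph{generalized almost complex structure} is an orthogonal endomorphism $\J$ of $E$ with $\J^2=-\id$. It is \emph{integrable}, or a \emph{generalized complex structure}, if its $\ii$-eigenbundle $L\subset E_\C$ is involutive. Then $L$ is a Lie algebroid and $(\Gamma(\Lambda^\bullet L^*),\dd_L)$ is elliptic. The map $y\mapsto y|_L:=\langle y,\cdot\rangle|_L$ is an isomorphism of real bundles $E\to L^*$.

The structures near $\J$ have eigenbundles $L_\varphi=\{u+\varphi u:u\in L\}$, where $\varphi\colon L\to\bar L$ is identified with the two-form $\varphi(u,v)=\langle\varphi u,v\rangle$. We write $\J_\varphi$ for such a structure, and call $\varphi$ integrable if $\J_\varphi$ is. A \emph{family of deformations} is a smooth map $s\mapsto\varphi(s)$ from a neighborhood of $0$ in some $\mathbb R^m$ to the integrable forms, with $\varphi(0)=0$. Its derivatives at $0$ are $\dd_L$-closed. Their cohomology classes are its \emph{Kodaira--Spencer classes}.

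\begin{theorem}[\cite{GuC}, see also {\cite[Sec.~4.1]{CP}}]\label{thm:gu}
There is a smooth map $t\mapsto\varphi_t\in\Gamma(\Lambda^2L^*)$ on a neighborhood of $0$ in $H^2(M,L)$, with $\varphi_0=0$, whose derivative at $0$ sends a class to its harmonic representative. The set $\mathcal K$ of those $t$ for which $\varphi_t$ is integrable is analytic. Every small integrable $\varphi$ with $\dd_L^*\varphi=0$ equals $\varphi_t$ for $t=[\prH\varphi]$.
\end{theorem}

A path $\J_t$ is \emph{generated by} $y_t\in\Gamma(E)$ if $\dot\J_t=[\ad_{y_t},\J_t]$. In that case every smooth path of sections $u_t\in\Gamma(L_t)$ satisfies
\begin{equation}\label{eq:gen}
\dot u_t-[y_t,u_t]\in\Gamma(L_t),
\end{equation}
and likewise for $\bar L_t$. In terms of $\varphi$ this reads
\begin{equation}\label{eq:phidot}
\dot\varphi(u,v)=\langle[y,u+\varphi u],v+\varphi v\rangle .
\end{equation}
At $\varphi=0$, equation~\eqref{eq:d} gives $\dot\varphi=-\dd_L(y|_L)$. In particular, for a real function $a$ the sections $\dd a$ and $\J\dd a$ preserve $\J$, because their restrictions to $L$ are multiples of $\dd_La$.

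\subsection{Generalized K\"ahler structures}

\begin{definition}
A \emph{generalized K\"ahler structure} is a pair $(\J_1,\J_2)$ of commuting generalized complex structures such that $\G:=-\J_1\J_2$ satisfies $\langle\G u,u\rangle>0$ for $u\neq0$.
\end{definition}

Fix such a structure and put $\ell_+=L_1\cap L_2$ and $\ell_-=L_1\cap\bar L_2$. Then
\begin{equation}\label{eq:split}
L_1=\ell_+\oplus\ell_-,\qquad L_2=\ell_+\oplus\bar\ell_-,\qquad E_\C=\ell_+\oplus\ell_-\oplus\bar\ell_+\oplus\bar\ell_- .
\end{equation}
The scalar product pairs $\ell_+$ with $\bar\ell_+$ and $\ell_-$ with $\bar\ell_-$, and all other pairings vanish. The anchor identifies the Lie algebroid $\ell_\pm$ with $T^{0,1}X_\pm$ for a complex manifold $X_\pm=(M,I_\pm)$, see~\cite{GuK}. Hence
\[
\A^k:=\Gamma(\Lambda^k\ell_+^*)\oplus\Gamma(\Lambda^k\ell_-^*)
\]
is the sum of two Dolbeault complexes. We write $\dbar$ for its differential and identify its cohomology $\HH^k$ with the harmonic space. Using $y\mapsto y|_{L_1}$, we also identify
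\[
\Gamma(E)=\A^1
\]
as real vector spaces. The restriction maps
\[
r_1\varphi=(\varphi|_{\ell_+},\varphi|_{\ell_-}),\qquad r_2\varphi=(\varphi|_{\ell_+},\bar\varphi|_{\ell_-})
\]
are real linear chain maps $r_i\colon\Gamma(\Lambda^\bullet L_i^*)\to\A^\bullet$. They induce $\rho_i\colon H^2(M,L_i)\to\HH^2$.

\subsubsection{Changes of potential}

Already the K\"ahler metrics on a fixed complex manifold depend on an arbitrary function. A finite-dimensional family can only be complete if this freedom is divided out.

\begin{definition}
A \emph{change of potential} is a smooth path of generalized K\"ahler structures $(\J_1,\J_{2,t})$ such that $\J_{2,t}$ is generated by $\G_t\dd a_t$ for real functions $a_t$. Two generalized K\"ahler structures are \emph{equivalent} if they are related by exact autoequivalences and changes of potential.
\end{definition}

Suppose that $\J_1$ and $\J_2$ come from the complex structure and the form $\omega$ of a K\"ahler metric. Then $\G\dd a$ is the gradient of $a$, and the path is $\dot\omega=\dd\dd^ca$. Compare the flows in~\cite{Hi2,GS,AGJ}.

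\begin{lemma}\label{lem:equiv}
Let $(\J_1,\J_{2,t})$, $t\in[0,1]$, be generalized K\"ahler, with $\J_{2,t}$ generated by $y_t$. Suppose that there are smooth paths of complex functions $\eta_{\pm,t}$ with $\langle y_t,u\rangle=\pi(u)\eta_{\pm,t}$ for all $u\in\ell_{\pm,t}$. Then the endpoints are equivalent.
\end{lemma}

\begin{proof}
Write $\eta_\pm=a_0\pm a_3-\ii(a_1\pm a_2)$ with real functions $a_j$. Pairing with $\ell_{\pm,t}$ shows that
\[
y_t=2(\dd a_0+\J_1\dd a_1+\J_{2,t}\dd a_2+\G_t\dd a_3).
\]
The first and third terms preserve $\J_{2,t}$. Let $F_t$ be the flow with $\frac{\dd}{\dd t}F_t^*=-F_t^*\ad_{2\J_1\dd a_1}$, covering $f_t$. Then $F_t^*\J_1=\J_1$, and $F_t^*\J_{2,t}$ is generated by $(F_t^*\G_t)\,\dd(2f_t^*a_3)$. So $(\J_1,F_t^*\J_{2,t})$ is a change of potential.
\end{proof}

\section{Exact autoequivalences acting on pairs}\label{sec:act}

In this section we parametrize exact autoequivalences by sections of $E$. We then define the defect $\kappa$ of a pair of structures and prove the two estimates on which the deformation theorem rests.

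\subsection{A family of exact autoequivalences}

Fix an auxiliary Riemannian metric. For small $\xi=X+\alpha\in\Gamma(E)$ define $\gamma\colon[0,1]\times M\to M$ by $\gamma(r,x)=\exp_x(rX_x)$, and put
\[
f_\xi=\gamma(1,\cdot),\qquad B_\xi=\int_0^1\iota_{\partial_r}\gamma^*H\,\dd r-\dd\alpha .
\]
The homotopy formula gives $\dd B_\xi=f_\xi^*H-H$. So we obtain an autoequivalence $F_\xi$.

\begin{lemma}\label{lem:chart}
There is a bundle endomorphism $c_\xi$ of $E$, depending pointwise and smoothly on the $1$-jet of $\xi$, with $c_0=\id$, such that every smooth path $\xi_t$ satisfies
\[
\tfrac{\dd}{\dd t}F_{\xi_t}^*=\ad_{y_t}F_{\xi_t}^*,\qquad y_t=c_{\xi_t}\dot\xi_t .
\]
In particular, $F_\xi$ is exact, and a path $F_{\xi_t}^*\J$ is generated by $c_{\xi_t}\dot\xi_t$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:chart}.
\end{proof}

Define $F_\xi^*\varphi$ by $F_\xi^*\J_\varphi=\J_{F_\xi^*\varphi}$. Nonlinear differential operators and the pull-back of tensor fields by diffeomorphisms are smooth tame~\cite[II.2.2, II.2.3]{Ham}. Hence $(\varphi,\xi)\mapsto F_\xi^*\varphi$ is smooth tame near $0$. The next statement is the gauge fixing of~\cite{GuC,CP}, written in our parametrization.

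\begin{corollary}\label{cor:slice}
For a generalized complex structure $L$ there is a smooth tame map $\varphi\mapsto\xi_L(\varphi)$, defined near $0$, with $\xi_L(0)=0$ and $\dd_L^*(F_{\xi_L(\varphi)}^*\varphi)=0$.
\end{corollary}

\begin{proof}
Identify $\Gamma(E)$ with $\Gamma(L^*)$. By~\eqref{eq:phidot} and Lemma~\ref{lem:chart}, Proposition~\ref{prop:NM} applies to the map $(\varphi,\xi)\mapsto-F_\xi^*\varphi$. Take $z=0$ there.
\end{proof}

\subsection{The defect of a pair}

Let $\varphi_i\in\Gamma(\Lambda^2L_i^*)$ be small, not necessarily integrable. Denote the deformed structures by $\J_i'$ and their eigenbundles by $L_i'$. Components are always taken with respect to~\eqref{eq:split}.

For $u\in\ell_+$ there are unique elements $u_1\in L_1'$ and $u_2\in L_2'$ which both have $\ell_+$-component $u$ and satisfy $u_1-u_2\in\bar\ell_+$. Indeed, write $u_1=(1+\varphi_1)(u+a)$ and $u_2=(1+\varphi_2)(u+b)$ with $a\in\ell_-$ and $b\in\bar\ell_-$. The condition becomes the linear system
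\[
a=(\varphi_2(u+b))_{\ell_-},\qquad b=(\varphi_1(u+a))_{\bar\ell_-},
\]
which is uniquely solvable for small $\varphi_i$. The lifts $u_1,u_2$ are linear in $u$, depend pointwise and smoothly on $(\varphi_1,\varphi_2)$, and equal $u$ when $\varphi_1=\varphi_2=0$. Put
\[
\kappa_+u:=u_1-u_2\in\bar\ell_+,\qquad\kappa_+(u,v):=\langle\kappa_+u,v\rangle .
\]

Replacing $L_2'$ by $\bar L_2'$ and exchanging $\ell_+$ with $\ell_-$, we obtain lifts $u_1\in L_1'$, $u_2\in\bar L_2'$ of $u\in\ell_-$ and a form $\kappa_-$. We call $\kappa=\kappa(\varphi_1,\varphi_2):=(\kappa_+,\kappa_-)$ the \emph{defect}. The proofs below are written for $\kappa_+$. Those for $\kappa_-$ follow by the same replacement.

\begin{lemma}\label{lem:defect}
The defect lies in $\A^2$. It vanishes if and only if $\J_1'$ and $\J_2'$ commute. Its derivative at the origin is $D\kappa(0,0)(\dot\varphi_1,\dot\varphi_2)=r_1\dot\varphi_1-r_2\dot\varphi_2$.
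\end{lemma}

\begin{proof}
An element of $\bar\ell_+$ has the same scalar product with $v$, $v_1$ and $v_2$. Since $L_1'$ and $L_2'$ are isotropic,
\[
\kappa_+(u,v)=\langle u_1-u_2,v_2\rangle=\langle u_1,v_2\rangle,\qquad
\kappa_+(v,u)=\langle v_1-v_2,u_1\rangle=-\langle u_1,v_2\rangle .
\]
So $\kappa_+$ is skew.

By uniqueness of the lifts, $u\mapsto u_1$ identifies $\ker\kappa_+$ with $L_1'\cap L_2'$ at each point. Likewise $\ker\kappa_-\cong L_1'\cap\bar L_2'$. The structures commute exactly when these two intersections span $L_1'$. As $L_1'$ has rank $2n$ and $\ell_\pm$ has rank $n$, this means $\kappa=0$.

Finally, $\kappa_+(u,v)=\varphi_1(u+a,v)-\varphi_2(u+b,v)$, and $a,b$ vanish at the origin.
\end{proof}

Positivity is an open condition. So a small integrable pair is generalized K\"ahler if and only if its defect vanishes.

\begin{lemma}\label{lem:var}
Keep $\J_1'$ fixed and let $\J_2'$ move along a path generated by $y$. Then for $u,v\in\Gamma(\ell_\pm)$,
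\begin{equation}\label{eq:var}
\dot\kappa_\pm(u,v)=\pi(u_2)\langle y,v_2\rangle-\pi(v_2)\langle y,u_2\rangle-\langle y,[u_2,v_2]\rangle .
\end{equation}
In particular, $\dot\kappa=\dbar y$ at $\varphi_1=\varphi_2=0$.
\end{lemma}

\begin{proof}
As $\dot u_1-\dot u_2\in\bar\ell_+$, we have $\dot\kappa_+(u,v)=\langle\dot u_1-\dot u_2,v_2\rangle$. The section $\dot u_1$ lies in $L_1'$ and has no $\ell_+$-component. It is therefore orthogonal to both $v_1$ and $\kappa_+v$, and hence to $v_2$. By~\eqref{eq:gen}, $\langle\dot u_2,v_2\rangle=\langle[y,u_2],v_2\rangle$. Now apply~\eqref{eq:d}.
\end{proof}

\subsection{Consequences of integrability}

The first estimate is the nonlinear Bianchi identity.

\begin{proposition}\label{prop:bianchi}
There is a constant $C$ such that every small integrable pair whose defect satisfies $\dbar^*\kappa=0$ obeys
\[
\|\kappa\|_1\le C\|\prH\kappa\|_0 .
\]
\end{proposition}

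\begin{proof}
Put $T(u,v,w)=\langle[u,v],w\rangle$. Let $u,v,w$ belong to one of finitely many fixed local frames of $\ell_+$ covering $M$. Integrability gives $T(u_1,v_1,w_1)=0=T(u_2,v_2,w_2)$. Subtracting, we find
\begin{equation}\label{eq:bianchi}
T(\kappa_+u,v_1,w_1)+T(u_2,\kappa_+v,w_1)+T(u_2,v_2,\kappa_+w)=0 .
\end{equation}
On the other hand, \eqref{eq:ax} and~\eqref{eq:d} give
\begin{align*}
T(\kappa_+u,v,w)&=-\pi(v)\kappa_+(u,w)+\pi(w)\kappa_+(u,v)+\kappa_+(u,[v,w]),\\
T(u,\kappa_+v,w)&=\pi(u)\kappa_+(v,w)-\kappa_+(v,[u,w]),\\
T(u,v,\kappa_+w)&=\kappa_+(w,[u,v]).
\end{align*}
These three expressions add up to $\dbar\kappa_+(u,v,w)$.

Let $\varepsilon=\|\varphi_1\|_{C^1}+\|\varphi_2\|_{C^1}$. The lifts of $u,v,w$ differ from $u,v,w$ by $O(\varepsilon)$ in $C^1$. Comparing with~\eqref{eq:bianchi}, we obtain the pointwise bound $|\dbar\kappa|\le C\varepsilon(|\kappa|+|\nabla\kappa|)$. Insert it into the elliptic estimate
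\[
\|\kappa\|_1\le C\bigl(\|\dbar\kappa\|_0+\|\dbar^*\kappa\|_0+\|\prH\kappa\|_0\bigr).
\]
For small $\varepsilon$ the first term on the right is absorbed by the left side.
\end{proof}

The second estimate extends the directions of Lemma~\ref{lem:equiv} to pairs which do not commute. The bundle $\{u_2:u\in\ell_+\}\oplus\{u_2:u\in\ell_-\}$ is close to $L_1$, and so is complementary to its conjugate. Therefore, for $\eta=(\eta_+,\eta_-)\in\A^0$ there is a unique real section $\mathcal D\eta$ of $E$ with
\begin{equation}\label{eq:D}
\langle\mathcal D\eta,u_2\rangle=\pi(u_2)\eta_\pm\qquad\text{for all }u\in\ell_\pm .
\end{equation}
The operator $\mathcal D\colon\A^0\to\A^1$ has order one, and its coefficients depend pointwise and smoothly on $(\varphi_1,\varphi_2)$. It equals $\dbar$ at the origin.

\begin{proposition}\label{prop:pot}
For a small integrable pair, the variation~\eqref{eq:var} in the direction $y=\mathcal D\eta$ satisfies
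\[
\|\dot\kappa\|_0\le C\|\eta\|_{C^1}\|\kappa\|_1 .
\]
\end{proposition}

\begin{proof}
Take $u,v$ from a fixed local frame of $\ell_+$, and let $w$ be the $\ell_+$-component of $[u_2,v_2]$. By integrability,
\[
e:=[u_2,v_2]-w_2\in\Gamma(L_2'),\qquad e':=[u_1,v_1]-w_1\in\Gamma(L_1').
\]
The section $e$ has no $\ell_+$-component, so it lies in $(1+\varphi_2)\bar\ell_-$. Since $\bar\ell_-\cap L_1=0$, this subbundle makes an angle with $L_1'$ which is bounded below. Hence $|e|\le C|e'-e|$. Moreover,
\[
e'-e=[\kappa_+u,v_1]+[u_2,\kappa_+v]-\kappa_+w,
\]
so that $|e|\le C(|\kappa|+|\nabla\kappa|)$. By~\eqref{eq:var} and~\eqref{eq:D},
\[
\dot\kappa_+(u,v)=\pi([u_2,v_2])\eta_+-\langle y,[u_2,v_2]\rangle=\pi(e)\eta_+-\langle y,e\rangle .
\]
As $|y|\le C|\dd\eta|$, the estimate follows.
\end{proof}

\section{The deformation theorem}\label{sec:def}

Let $\varphi_{i,t}$ and $\mathcal K_i$ be given by Theorem~\ref{thm:gu} for $\J_i$, and write $\J_{i,t}$ for the corresponding structures.

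\begin{theorem}\label{thm:def}
Let $(\J_1,\J_2)$ be a generalized K\"ahler structure on a compact manifold. There are an open neighborhood $\mathcal W$ of $0$ in $H^2(M,L_1)\oplus H^2(M,L_2)\oplus\HH^1$ and smooth maps
\[
\mathcal W\ni\tau=(t_1,t_2,h)\longmapsto\xi_\tau\in\Gamma(E),\qquad\phi\colon\mathcal W\longrightarrow\HH^2,
\]
vanishing at $0$, with the following properties.
\begin{enumerate}
\item The pair $(\J_{1,t_1},F_{\xi_\tau}^*\J_{2,t_2})$ is generalized K\"ahler if and only if $\tau$ lies in
\[
\mathcal M:=\{\tau\in\mathcal W:t_1\in\mathcal K_1,\ t_2\in\mathcal K_2,\ \phi(\tau)=0\}.
\]
\item $D\phi(0)\tau=\rho_1t_1-\rho_2t_2$.
\item Every generalized K\"ahler structure sufficiently close to $(\J_1,\J_2)$ is equivalent to the pair given by some $\tau\in\mathcal M$. Along a smooth family through $(\J_1,\J_2)$, the parameter $\tau$ can be chosen smoothly, with value $0$ at $(\J_1,\J_2)$.
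\end{enumerate}
\end{theorem}

We construct the family in Section~\ref{sec:family} and show in Section~\ref{sec:complete} that it is locally complete.

\subsection{Construction of the family}\label{sec:family}

For small $p=(\varphi_1,\varphi_2)$ and $\xi\in\Gamma(E)=\A^1$, define the smooth tame map
\[
\E(p,\xi):=\kappa(\varphi_1,F_\xi^*\varphi_2)\in\A^2 .
\]
By Lemmas~\ref{lem:chart} and~\ref{lem:var}, $D_\xi\E(p,\xi)\dot\xi$ is given by~\eqref{eq:var} with $y=c_\xi\dot\xi$. It is thus a first-order differential operator in $\dot\xi$, whose coefficients are smooth tame functions of $(p,\xi)$. At the origin it equals $\dbar$.

Proposition~\ref{prop:NM} therefore applies. For small $p$ and small closed $z\in\A^1$, it provides a unique small solution $\xi=\Xi(p,z)$ of
\begin{equation}\label{eq:Xi}
\prZ\xi=z,\qquad Q\E(p,\xi)=0,
\end{equation}
and $\Xi$ is smooth tame. Put
\[
\Phi(p,z):=\prH\E(p,\Xi(p,z))\in\HH^2 .
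\]

\begin{proposition}\label{prop:all}
Let $p$ be small and integrable, and let $\xi$ be small. The pair $(\J_{\varphi_1},F_\xi^*\J_{\varphi_2})$ is generalized K\"ahler if and only if $\xi=\Xi(p,z)$ for a small closed $z$ with $\Phi(p,z)=0$. Moreover,
\begin{equation}\label{eq:DPhi}
D\Phi(0,0)(\dot\varphi_1,\dot\varphi_2,\dot z)=\prH(r_1\dot\varphi_1-r_2\dot\varphi_2).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:defect}, the pair is generalized K\"ahler exactly when $\E(p,\xi)=0$. In that case $\xi$ solves~\eqref{eq:Xi} with $z=\prZ\xi$, and $\Phi(p,z)=0$. Conversely, let $\xi=\Xi(p,z)$ and $\Phi(p,z)=0$. Then the defect of the integrable pair $(\varphi_1,F_\xi^*\varphi_2)$ is coclosed and has no harmonic part. It vanishes by Proposition~\ref{prop:bianchi}.

The derivative of $\E$ at the origin is $r_1\dot\varphi_1-r_2\dot\varphi_2+\dbar\dot\xi$. Since $\prH\dbar=0$, this gives~\eqref{eq:DPhi}.
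\end{proof}

For $\tau=(t_1,t_2,h)$ we set $p_\tau=(\varphi_{1,t_1},\varphi_{2,t_2})$ and
\begin{equation}\label{eq:family}
\xi_\tau:=\Xi(p_\tau,h),\qquad\phi(\tau):=\Phi(p_\tau,h).
\end{equation}

\subsection{Proof of local completeness}\label{sec:complete}

Proposition~\ref{prop:all} still involves the infinite-dimensional parameter $z$. We show that its exact part can be removed by an equivalence.

\begin{proposition}\label{prop:retract}
Let $(p,\xi_0)$ be sufficiently small, with $p$ integrable and $\E(p,\xi_0)=0$. There is $h\in\HH^1$ with $\Phi(p,h)=0$ such that the generalized K\"ahler structures defined by $\xi_0$ and by $\Xi(p,h)$ are equivalent. The element $h$ tends to $0$ with $(p,\xi_0)$, and it varies smoothly in smooth families.
\end{proposition}

\begin{proof}
Put $h_0=\prH\xi_0$ and $\zeta=Q\xi_0\in\A^0$. Then $\prZ\xi_0=h_0+\dbar\zeta$, and so $\xi_0=\Xi(p,h_0+\dbar\zeta)$. We will shrink $\dbar\zeta$ linearly to zero and adjust the harmonic part on the way.

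\emph{Definition of the path.} For small $\xi$ let $\Lambda_\xi:=c_\xi^{-1}\mathcal D\colon\A^0\to\A^1$, where $\mathcal D$ is formed with the pair $(\varphi_1,F_\xi^*\varphi_2)$. This is a first-order operator which equals $\dbar$ at $(p,\xi)=0$. By Lemma~\ref{lem:inv}, the equation
\[
\eta+Q(\Lambda_\xi-\dbar)\eta=-\zeta
\]
has a unique solution $\eta=\eta(\xi)$, depending smoothly on $(p,\xi,\zeta)$. It lies in $\im\dbar^*$, so $Q\dbar\eta=\eta$, and hence
\begin{equation}\label{eq:eta}
Q\Lambda_\xi\eta(\xi)=-\zeta .
\end{equation}
Consider the ordinary differential equation in $\HH^1$
\begin{equation}\label{eq:ode}
\dot h_t=\prH\Lambda_{\xi_t}\eta(\xi_t),\qquad\text{where }\xi_t:=\Xi\bigl(p,h_t+(1-t)\dbar\zeta\bigr),
\end{equation}
with initial value $h_0$. Its right side is smooth in all variables and vanishes when $\zeta=0$. So for small $(p,\xi_0)$ the solution exists on $[0,1]$, stays small and depends smoothly on parameters.

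\emph{The path consists of generalized K\"ahler structures.} Abbreviate
\[
\eta_t=\eta(\xi_t),\qquad\kappa_t=\E(p,\xi_t),\qquad P_t=D_\xi\E(p,\xi_t),\qquad e_t=\dot\xi_t-\Lambda_{\xi_t}\eta_t .
\]
Below, $C$ denotes constants independent of $t\in[0,1]$. Since $c_{\xi_t}\Lambda_{\xi_t}=\mathcal D$, Proposition~\ref{prop:pot} gives
\begin{equation}\label{eq:est1}
\|P_t\Lambda_{\xi_t}\eta_t\|_0\le C\|\kappa_t\|_1 .
\end{equation}
By~\eqref{eq:eta}, \eqref{eq:ode} and $\prZ=\prH+\dbar Q$, we have
\[
\prZ\Lambda_{\xi_t}\eta_t=\dot h_t-\dbar\zeta=\prZ\dot\xi_t .
\]
Thus $\prZ e_t=0$, that is, $e_t=Q\dbar e_t$. Differentiating $Q\kappa_t=0$ gives $QP_t\dot\xi_t=0$. Therefore
\[
e_t+Q(P_t-\dbar)e_t=-QP_t\Lambda_{\xi_t}\eta_t .
\]
The operator $Q$ is bounded from $L^2$ to $W^{1,2}$, and the coefficients of $P_t-\dbar$ are uniformly small. With~\eqref{eq:est1} we conclude that
\begin{equation}\label{eq:est2}
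\|e_t\|_1\le C\|\kappa_t\|_1 .
\end{equation}
Now $\dot\kappa_t=P_t\Lambda_{\xi_t}\eta_t+P_te_t$. Combining~\eqref{eq:est1}, \eqref{eq:est2} and Proposition~\ref{prop:bianchi}, we find
\[
\|\prH\dot\kappa_t\|_0\le\|\dot\kappa_t\|_0\le C\|\kappa_t\|_1\le C\|\prH\kappa_t\|_0 .
\]
As $\kappa_0=0$, Gr\"onwall's lemma gives $\prH\kappa_t=0$ for all $t$. Then $\kappa_t=0$ by Proposition~\ref{prop:bianchi}, and $e_t=0$ by~\eqref{eq:est2}.

\emph{The endpoints are equivalent.} The path $F_{\xi_t}^*\J_{\varphi_2}$ is generated by $c_{\xi_t}\dot\xi_t=\mathcal D\eta_t$. Since $\kappa_t=0$, the lifts $u_2$ in~\eqref{eq:D} run through the bundles $\ell_{\pm,t}$ of the deformed structure. So Lemma~\ref{lem:equiv} applies, and $h=h_1$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:def}]
Define $\xi_\tau$ and $\phi$ by~\eqref{eq:family}. Autoequivalences preserve integrability, so statements 1 and 2 follow from Proposition~\ref{prop:all} and Theorem~\ref{thm:gu}.

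For statement 3, let $(\varphi_1,\varphi_2)$ be a small generalized K\"ahler pair. Apply $F_{\xi_{L_2}(\varphi_2)}^*$ to both members. By Corollary~\ref{cor:slice} and Theorem~\ref{thm:gu}, the result has the form $(\varphi_1',\varphi_{2,t_2})$. Next apply $F_{\xi_0}^*$ to both members, where $\xi_0=\xi_{L_1}(\varphi_1')$. This yields a pair $(\varphi_{1,t_1},F_{\xi_0}^*\varphi_{2,t_2})$, which is still generalized K\"ahler. Proposition~\ref{prop:retract} replaces $\xi_0$ by $\xi_\tau$ with $\tau=(t_1,t_2,h)\in\mathcal M$. Each step is continuous at the origin, fixes it, and is smooth in smooth families.
\end{proof}

\begin{corollary}
Near $0$, the following hold.
\begin{enumerate}
\item If $\HH^2=0$, then $\mathcal M=\mathcal K_1\times\mathcal K_2\times\HH^1$.
\item If $\mathcal K_1,\mathcal K_2$ are open and $\im\rho_1+\im\rho_2=\HH^2$, then $\mathcal M$ is a manifold of real dimension
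\[
2\bigl(\dim_\C H^2(M,L_1)+\dim_\C H^2(M,L_2)+\dim_\C\HH^1-\dim_\C\HH^2\bigr).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case $\phi=0$. In the second case $\phi$ is a submersion at $0$.
\end{proof}

\begin{remark}
For a K\"ahler K3 surface the formula gives $2(22+22-2)=84$. This is the dimension of the space of pairs of orthogonal positive planes in $\mathbb R^{4,20}$, in agreement with~\cite{Huy}. In general, different points of $\mathcal M$ may define equivalent structures. We have also only shown that $\phi$ is smooth, and make no claim that it is analytic.
\end{remark}

\section{Stability of generalized K\"ahler structures}\label{sec:stab}

We now turn to the stability problem. After the general criterion, we treat structures with a closed spinor, Lie groups and four-manifolds.

\subsection{The stability theorem}

\begin{definition}
The structure $\J_1$ is \emph{stable} in the pair $(\J_1,\J_2)$ if there is a smooth map $\Theta$ from a neighborhood of $0$ in $\Gamma(\Lambda^2L_1^*)$ to $\Gamma(\Lambda^2L_2^*)$, with $\Theta(0)=0$, such that $(\J_\varphi,\J_{\Theta(\varphi)})$ is generalized K\"ahler for every integrable $\varphi$. A family of deformations of $\J_i$ is \emph{transversal} if $\rho_i$ maps its Kodaira--Spencer classes onto $\HH^2$.
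\end{definition}

Exchanging $\J_1$ and $\J_2$ replaces $X_-$ by its conjugate and does not affect transversality. So all statements below have a mirror image.

\begin{theorem}\label{thm:stab}
Let $(\J_1,\J_2)$ be a generalized K\"ahler structure on a compact manifold.
\begin{enumerate}
\item If $\HH^2=0$, then any two small integrable deformations $\J_1',\J_2'$ form a generalized K\"ahler pair after $\J_2'$ is moved by an exact autoequivalence, which depends smoothly on them.
\item If $\J_2$ has a transversal family, then $\J_1$ is stable.
\item If $\J_1$ is stable and has a transversal family, then $\J_2$ has a transversal family.
\end{enumerate}
\end{theorem}

\begin{proof}
For statement 1, take $F_{\Xi(p,0)}$ in Proposition~\ref{prop:all}.

For statement 2, let $\varphi_2(s)$ be a transversal family. Restrict $s$ to a linear subspace which is mapped isomorphically onto $\HH^2$, and consider the smooth tame map
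\[
\Psi(\varphi,s):=\Phi\bigl((\varphi,\varphi_2(s)),0\bigr).
\]
By~\eqref{eq:DPhi}, the matrix $D_s\Psi$ is invertible at the origin, and hence nearby. The Nash--Moser theorem, applied to $(\varphi,s)\mapsto(\varphi,\Psi(\varphi,s))$, gives a smooth solution $s(\varphi)$ of $\Psi=0$ with $s(0)=0$. Put $p=(\varphi,\varphi_2(s(\varphi)))$. By Proposition~\ref{prop:all}, we may take
\[
\Theta(\varphi):=F_{\Xi(p,0)}^*\varphi_2(s(\varphi)).
\]

For statement 3, let $\varphi_1(s)$ be transversal and put $\varphi_2(s)=\Theta(\varphi_1(s))$. Differentiating $\kappa(\varphi_1(s),\varphi_2(s))=0$ at $s=0$ gives $r_1\dot\varphi_1=r_2\dot\varphi_2$. So $\varphi_2(s)$ is transversal as well.
\end{proof}

\subsection{Structures with a closed pure spinor}

Suppose that $\J_2$ is defined by a nowhere vanishing pure spinor $\psi$ which is closed for the $H$-twisted differential. The splitting $L_2=\ell_+\oplus\bar\ell_-$ makes $\Gamma(\Lambda^\bullet L_2^*)$ a double complex, with $\dd_{L_2}=\dd'+\dd''$. Clifford multiplication on $\psi$ identifies it with a double complex of differential forms. We quote two facts about this situation.
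\begin{itemize}
\item For a suitable metric, the Laplacians of $\dd'$, $\dd''$ and $\dd_{L_2}$ agree up to constant factors. These are Gualtieri's K\"ahler identities~\cite{GuD}, see also~\cite{Cav}.
\item The deformations of $\J_2$ are unobstructed, that is, $\mathcal K_2$ is a neighborhood of $0$. This is the generalized Bogomolov--Tian--Todorov theorem~\cite{Go2,Li}.
\end{itemize}

\begin{corollary}\label{cor:goto}
If $\J_2$ has a closed pure spinor, then $\J_1$ is stable. If $\J_1$ has a closed pure spinor, then $\J_1$ is stable if and only if $\J_2$ has a transversal family.
\end{corollary}

\begin{proof}
Suppose that $\J_2$ has a closed pure spinor. A class in $H^{0,2}(X_+)$ has a $\dd'$-harmonic representative of bidegree $(2,0)$. This representative is $\dd_{L_2}$-closed and restricts to zero on $\bar\ell_-$. The same argument applies to $H^{0,2}(X_-)$, with $\dd''$ and bidegree $(0,2)$. Hence $\rho_2$ is surjective, and the Kuranishi family of $\J_2$ is transversal. The same holds with the indices exchanged. Both claims now follow from Theorem~\ref{thm:stab}.
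\end{proof}

For analytic one-parameter families, the first claim is due to Goto~\cite{Go1}, who also obtains analytic dependence on the parameter.

\subsection{Compact Lie groups}

Let $G$ be a compact connected Lie group of even dimension, with a bi-invariant metric, its Cartan three-form and a maximal torus $T$. Then $E\cong G\times(\mathfrak g\oplus\mathfrak g)$, where the scalar product has opposite signs on the two summands. On constant sections the Dorfman bracket is the Lie bracket~\cite{ABM}.

Choose nilradicals $\mathfrak n_\pm$ of Borel subalgebras containing $\mathfrak t_\C$, and isotropic subspaces $\mathfrak a_\pm$ with $\mathfrak t_\C=\mathfrak a_\pm\oplus\bar{\mathfrak a}_\pm$. The \emph{standard} generalized K\"ahler structures~\cite{GuK} have $\ell_\pm=G\times(\mathfrak a_\pm\oplus\mathfrak n_\pm)$, placed in the first and second summand respectively.

\begin{corollary}
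In every standard generalized K\"ahler structure on $G$, both $\J_1$ and $\J_2$ are stable.
\end{corollary}

\begin{proof}
The complex manifold $X_\pm$ is a holomorphic principal bundle over a flag manifold, with fiber the complex torus $T$. Extend the elements of $\Lambda^k\mathfrak a_\pm^*$ by zero on $\mathfrak n_\pm$. They are $\dbar$-closed, because the derived algebra of $\mathfrak a_\pm\oplus\mathfrak n_\pm$ lies in $\mathfrak n_\pm$. They restrict isomorphically to $H^{0,k}$ of each fiber. The flag manifold has $H^{0,k}=0$ for $k>0$, so the Leray spectral sequence gives $H^{0,k}(X_\pm)=\Lambda^k\mathfrak a_\pm^*$.

Now regard $s\in\Lambda^2(\mathfrak a_+\oplus\bar{\mathfrak a}_-)^*$ as a constant section of $\Lambda^2L_2^*$. Its graph is the sum of $\mathfrak n_+\oplus\bar{\mathfrak n}_-$ and a maximal isotropic subspace of $\mathfrak t_\C\oplus\mathfrak t_\C$. This is a subalgebra, so $s$ is integrable. By the first paragraph, the resulting family is transversal. The same construction works for $\J_1$, and Theorem~\ref{thm:stab} applies.
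\end{proof}

\subsection{Four-manifolds}

We use the following facts from bi-Hermitian geometry~\cite{GuK,Hi1}. The structures $I_\pm$ are orthogonal for a common metric $g$, and their Hermitian forms satisfy $\dd^c_+\omega_+=-\dd^c_-\omega_-$. The tensor $\sigma=[I_+,I_-]g^{-1}$ is the real part of a holomorphic bivector field, both on $X_+$ and on $X_-$.

The Poisson structure of $\J_1$ is a constant multiple of $Ag^{-1}$, where $A=I_+-I_-$. If $A$ is invertible, the inverse of this Poisson structure is a symplectic form. Up to an overall sign it tames both $I_+$ and $-I_-$, because
\[
g(I_+Y,AY)=g(-I_-Y,AY)=\tfrac12|AY|^2 .
\]

Suppose that $\dim M=4$ and that $I_\pm$ induce the same orientation. Then $\sigma$ vanishes exactly where $I_+=\pm I_-$, and $A$ is invertible wherever it is nonzero. If $p_g(X_+)>0$, then the product of $\sigma$ with a nonzero holomorphic two-form is constant. In that case either $\sigma$ vanishes identically, or it vanishes nowhere and the canonical bundle is trivial.

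\begin{corollary}
A compact generalized K\"ahler four-manifold with odd first Betti number has $\HH^2=0$. Hence Theorem~\ref{thm:stab}(1) applies, and both $\J_1$ and $\J_2$ are stable.
\end{corollary}

\begin{proof}
Suppose that $I_\pm$ induce opposite orientations. By the classification of Apostolov and Gualtieri~\cite[Thm~1]{AG}, the only cases with $b_1$ odd are Hopf and Inoue surfaces. These have $p_g=0$.

Now suppose that the orientations agree and, say, $p_g(X_+)>0$. If $\sigma=0$, then $I_+=\pm I_-$, so $\dd^c_+\omega_+=0$ and $X_+$ is K\"ahler. If $\sigma$ vanishes nowhere, then $X_+$ is tamed by a symplectic form, and such a surface is K\"ahler~\cite{LZ}. Both cases contradict the parity of $b_1$.
\end{proof}

Finally, we show that some hypothesis is necessary. The use of the Hodge index theorem below follows Dr\u{a}ghici's comparison of the K\"ahler and symplectic cones~\cite{Dr}.

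\begin{proposition}
Let $M\subset\C P^3$ be a smooth quintic surface. Let $\omega$ be a K\"ahler form representing the canonical class, and let $\Omega\neq0$ be a holomorphic two-form. For $s\neq0$, the generalized complex structure of the symplectic form $\omega_s=\omega+s\operatorname{Re}\Omega$ does not belong to any generalized K\"ahler pair.
\end{proposition}

\begin{proof}
Suppose that it is the member $\J_1$ of such a pair. Up to sign, $\omega_s$ tames $I_+$ and $-I_-$. It also tames the complex structure of the quintic. So all three induce the same orientation, and $c_1(X_+)=\pm[\omega]\neq0$.

Since $b_1(M)=0$ and $b^+(M)=9$, the surface $X_+$ is K\"ahler with $p_g=4$. Its canonical bundle is nontrivial, so $\sigma=0$. As $A$ is invertible, this forces $I_-=-I_+$. Then $\omega_s$ is a constant multiple of $\omega_+$ and has type $(1,1)$ on $X_+$.

Thus $[\omega]$ and $[\operatorname{Re}\Omega]$ both lie in $H^{1,1}(X_+,\mathbb R)$. They are orthogonal and have positive squares. This contradicts the Hodge index theorem.
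\end{proof}

\appendix

\section{The derivative of the family $F_\xi$}\label{app:chart}

Here we prove Lemma~\ref{lem:chart}. Let $\xi_t=X_t+\alpha_t$, and write $f$ and $B$ for $f_{\xi_t}$ and $B_{\xi_t}$. Put $Y=(\dd f)^{-1}\dot f$, so that $\frac{\dd}{\dd t}f^*=\mathcal L_Yf^*$. For a fixed section $u_0$, set $u=e^Bf^*u_0$. Then
\[
\dot u=\mathcal L_Yu+\iota_{\pi u}(\dot B-\mathcal L_YB),\qquad
[Y+\beta,u]=\mathcal L_Yu+\iota_{\pi u}(\iota_YH-\dd\beta).
\]
Since $\dd B=f^*H-H$, these two expressions agree provided that
\begin{equation}\label{eq:beta}
\dd\beta=\dd\iota_YB+\iota_Yf^*H-\dot B .
\end{equation}

Let $\Gamma(t,r,x)=\exp_x(rX_t(x))$, and decompose
\[
\Gamma^*H=k+\dd t\wedge k'+\dd r\wedge k''+\dd t\wedge\dd r\wedge\theta,
\]
where $k,k',k'',\theta$ are forms on $M$ depending on $(t,r)$. As $H$ is closed, $\partial_tk''-\partial_rk'+\dd\theta=0$. Moreover, $k'=0$ at $r=0$ and $k'=\iota_Yf^*H$ at $r=1$. Since $B=\int_0^1k''\,\dd r-\dd\alpha$, integration over $r$ gives
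\[
\dot B=\iota_Yf^*H-\dd\Bigl(\dot\alpha+\int_0^1\theta\,\dd r\Bigr).
\]
Hence~\eqref{eq:beta} is solved by $\beta=\dot\alpha+\iota_YB+\int_0^1\theta\,\dd r$, and we define $c_\xi\dot\xi:=Y+\beta$. At each point this is linear in the value of $\dot\xi$ and smooth in the $1$-jet of $\xi$. At $\xi=0$ we have $Y=\dot X$, $B=0$ and $\theta=0$, so $c_0=\id$.\qed

\section{Gauge fixing by the Nash--Moser theorem}\label{app:NM}

We use two results of Hamilton~\cite{Ham}.
\begin{itemize}
\item \emph{The Nash--Moser theorem}~\cite[III.1.1.1]{Ham}. Consider a smooth tame map on an open subset of a tame Fr\'echet space, with values in a tame Fr\'echet space. If its derivatives are invertible and the inverses form a smooth tame family, then the map is locally invertible with smooth tame inverse.
\item \emph{Tame inversion of elliptic operators}~\cite[II.3.3]{Ham}. Let $P$ be a linear differential operator of fixed order on a compact manifold. Let $i$ and $j$ be fixed continuous linear maps from and to finite-dimensional spaces. The coefficients for which $P$ is elliptic and $(u,x)\mapsto(Pu+ix,ju)$ is invertible form an open set. On this set the inverses form a smooth tame family.
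\end{itemize}

Let $(\A^\bullet,\dd)$ be any elliptic complex of first-order operators on $M$, with Laplacian $\Delta$. Perturbations need only be real linear. The next two statements adapt the arguments of~\cite{CP1} and~\cite[Sec.~4, App.~B]{CP}.

\begin{lemma}\label{lem:inv}
Let $\delta(q)\colon\A^k\to\A^{k+1}$ be first-order differential operators whose coefficients are smooth tame functions of $q$, with $\delta(0)=0$. Then $\id+Q\delta(q)$ is invertible for small $q$, and the inverses form a smooth tame family.
\end{lemma}

\begin{proof}
We have $\Delta Q=\dd^*$ and $\prH Q=0$. So $u+Q\delta u=w$ is equivalent to the system
\[
(\Delta+\dd^*\delta)u+x=\Delta w,\qquad\prH u=\prH w
\]
for $(u,x)\in\A^k\oplus\mathcal H^k$. Here $x=0$ holds automatically, because the other terms of the first equation are orthogonal to $\mathcal H^k$. At $q=0$ the operator $\Delta+\dd^*\delta$ is elliptic and the left sides define an invertible map. Hamilton's second result now applies.
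\end{proof}

\begin{proposition}\label{prop:NM}
Let $\E(p,\xi)\in\A^2$ be a smooth tame function of $(p,\xi)$ near $0$, where $p$ lies in a tame Fr\'echet space and $\xi\in\A^1$. Suppose that $D_\xi\E(p,\xi)$ is a first-order differential operator whose coefficients are smooth tame functions of $(p,\xi)$. Suppose also that $\E(0,0)=0$ and $D_\xi\E(0,0)=\dd$. Then for small $p$ and small closed $z\in\A^1$, the equations
\[
\prZ\xi=z,\qquad Q\E(p,\xi)=0
\]
have a unique solution $\xi=\Xi(p,z)$ in a fixed neighborhood of $0$. The map $\Xi$ is smooth tame, and $\Xi(0,0)=0$.
\end{proposition}

\begin{proof}
Put $\Sigma(p,\xi)=\prZ\xi+Q\E(p,\xi)$. The first summand is closed and the second is coexact. So the two equations are together equivalent to $\Sigma(p,\xi)=z$. We have
\[
D_\xi\Sigma=\id+Q(D_\xi\E-\dd),
\]
which has a smooth tame family of inverses near $0$ by Lemma~\ref{lem:inv}. The derivative of $(p,\xi)\mapsto(p,\Sigma(p,\xi))$ is triangular, so the same holds for it. The Nash--Moser theorem completes the proof.
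\end{proof}

\end{document}
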